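\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\TA}{\mathrm{TA}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Exponential automorphisms of rank three in three variables\\ are never co-tame}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A polynomial automorphism is called {\it co-tame} if every tame automorphism is a word in it and affine automorphisms. In 2020, Yasuda showed that the exponential of one particular locally nilpotent derivation of rank three in three variables, known to be non-tame, is not co-tame. We prove that no locally nilpotent derivation of rank three in three variables has a co-tame exponential, over any field of characteristic zero. In fact, these exponentials generate a normal subgroup all of whose non-identity elements are neither tame nor co-tame. This fails as soon as one adds the conjugates of a non-trivial exponential of smaller rank.
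\end{abstract}

\section{Introduction}

Throughout, $k$ is a field of characteristic zero and $k[{\bf x}]=k[x_1,\ldots,x_n]$. We identify $\phi\in\mathrm{Aut}_kk[{\bf x}]$ with $(\phi(x_1),\ldots,\phi(x_n))$. It is {\it affine} if all $\phi(x_i)$ have degree one, and {\it triangular} if $\phi(x_i)\in k^*x_i+k[x_1,\ldots,x_{i-1}]$ for all $i$. The affine automorphisms form a group $\Aff_n(k)$. Together with the triangular ones they generate the group $\TA_n(k)$ of {\it tame} automorphisms. Every automorphism is tame when $n=2$, by the theorem of Jung and van der Kulk. Shestakov-Umirbaev \cite{SU} proved that this is false when $n=3$.

\begin{dfn}[Edo \cite{Edo}]
An automorphism $\phi$ is {\it co-tame} if $\TA_n(k)\subset\langle\phi,\Aff_n(k)\rangle$.
\end{dfn}

Let $n\ge3$. By results of Derksen and Bodnarchuk, all non-affine triangular automorphisms are co-tame (see \cite{EL2}). So is Nagata's automorphism \cite{Edo}, and so is every non-affine $\exp hD$ with $D$ a triangular derivation and $h\in\ker D$ \cite{EL2}. In the other direction, Edo-Lewis \cite{EL} found non-affine tame automorphisms in three variables which are not co-tame.

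Locally nilpotent derivations of rank three in three variables were discovered by Freudenburg (see \cite{Fre}). Kuroda \cite{Kur} constructed large families of them and showed that their exponentials are not tame. Yasuda \cite{Yas} proved, with the help of a computer, that the exponential of one of them is not co-tame. His derivation is the Jacobian derivation of $f=x_1x_3-x_2^2$ and $x_3f^2+2x_1x_2f+x_1^3$. Co-tameness is defined in terms of the chosen coordinates, so this result does not decide the question even for the conjugates of his example.

In this paper we treat all locally nilpotent derivations of rank three in three variables, and all products of their exponentials. No classification of the derivations is used. The statement is special to $n=3$: for $n\ge4$ there are derivations of rank $n$ with co-tame exponential (see \cite[Section 1]{Yas}).

We let the automorphism group act on a simply connected complex of valuations, and we cut this complex along the fixed sets of the exponentials to obtain a tree. A complex of valuations for the tame group was studied by Lamy-Przytycki \cite{LP}; see also \cite{Liu} for actions on valuations in the log Calabi-Yau setting. We obtain ours by varying an ample divisor, as in the Sarkisov program of Hacon-McKernan \cite{HM}. That method was used in \cite{BLZ} to find normal subgroups of Cremona groups. The passage to a tree follows the pattern of the projection axioms of \cite{BBF}.

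\section{Main result}

From now on $n=3$, $B:=k[{\bf x}]$ and $G:=\mathrm{Aut}_kB$. A $k$-derivation $D$ of $B$ is {\it locally nilpotent} if each element of $B$ is killed by a power of $D$. Then $\exp D:=\sum_iD^i/i!$ belongs to $G$. A {\it variable} is a polynomial $\phi(x_1)$ with $\phi\in G$, and $D$ has {\it rank three} if it kills no variable.

We call $D$ {\it irreducible} if $D(B)$ lies in no proper principal ideal. Each nonzero locally nilpotent derivation is of the form $hD$, where $D$ is irreducible and locally nilpotent and $h\in\ker D$. Here $D$ is determined by its kernel up to a scalar (cf.\ \cite{Fre}). Let $\cD$ be the set of irreducible locally nilpotent derivations of rank three, taken up to scalars. The group $G$ acts on $\cD$ by conjugation. We set
$$U_D:=\{\exp hD\mid h\in\ker D\},\qquad N:=\langle U_D\mid D\in\cD\rangle .$$
Thus $N$ is generated by all the exponentials of rank three, and it is normal in $G$.

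\begin{thm}\label{main}
We have $N\cap\TA_3(k)=\{\id\}$ and $\langle N,\Aff_3(k)\rangle\cap\TA_3(k)=\Aff_3(k)$. Hence every element of $N\setminus\{\id\}$ is neither tame nor co-tame. In particular, $\exp D$ is not co-tame for any locally nilpotent derivation $D$ of rank three.
\end{thm}

We deduce this from the following theorem.

\begin{thm}\label{tree}
Let $k$ be algebraically closed. There are a $G$-set $\cR$ and a $G$-invariant tree with vertex set $\cD\sqcup\cR$, each edge of which joins $\cD$ to $\cR$, such that

{\rm (i)} for each $D\in\cD$, the group $U_D$ acts freely on the set of edges at $D$;

{\rm (ii)} $\TA_3(k)$ fixes a vertex $\tau_0\in\cR$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Having rank three is preserved by field extensions (Lemma \ref{rank}). Let $G$ act on the tree $\cT$ attached to $\bar k$. The groups $U_D$ are still taken over $k$, and we put $U_D=\{\id\}$ for the vertices $D$ which are not defined over $k$.

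Proceeding outwards from $\tau_0$, choose a subtree $\cT_0\ni\tau_0$ as follows. At each of its vertices in $\cR$ it contains all the edges. At each of its vertices $D$ it contains exactly one edge of each $U_D$-orbit. Let $u=u_1\cdots u_l$, where $l\ge1$, $u_i\in U_{D_i}\setminus\{\id\}$, $D_i\in\cT_0$ and $D_i\ne D_{i+1}$. Join the vertices
$$\tau_0,\quad D_1,\quad u_1D_2,\quad\ldots,\quad u_1\cdots u_{l-1}D_l,\quad u\tau_0$$
successively by geodesics. This path does not backtrack, because $u_ie'\ne e$ for any edges $e,e'$ of $\cT_0$ at $D_i$. Hence $u\tau_0\neq\tau_0$.

So the groups $U_D$ with $D\in\cT_0$ generate their free product $N_0$, and $N_0\cap\TA_3(k)=\{\id\}$. The subgraph $N_0\cT_0$ contains all the edges at each of its vertices, so it equals $\cT$. Thus every $U_D$ is conjugate under $N_0$ to a subgroup of $N_0$, and $N=N_0$. The other assertions follow, since $\langle N,\Aff_3(k)\rangle=N\cdot\Aff_3(k)$.
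\end{proof}

We also obtain a general form of the amalgamated product found by Yasuda \cite{Yas}.

\begin{cor}
The group $N$ is the free product of some of the abelian groups $U_D$. Moreover, let $D\in\cD$, let $T$ be any subgroup of $\TA_3(k)$, and let $S$ be the stabilizer of $\ker D$ in $T$. Then $\langle T,U_D\rangle$ is the amalgamated free product of $T$ and $U_D\rtimes S$ over $S$.
\end{cor}

\begin{proof}
The first part was shown above. Let $e$ be the edge at $D$ pointing to $\tau_0$. If $t\in T\setminus S$, then $tD\ne D$ is as far from $\tau_0$ as $D$ is, so $e$ also points to $tD$. Let $w=t_0u_1t_1\cdots u_lt_l$ with $l\ge1$, $u_i\in U_D\setminus\{\id\}$, $t_i\in T$ and $t_1,\ldots,t_{l-1}\notin S$. Since $u_ie\ne e$, the path through $\tau_0,t_0D,t_0u_1t_1D,\ldots,w\tau_0$ does not backtrack. Hence $w\neq\id$.
\end{proof}

The next proposition shows that the conclusion about normal subgroups characterizes rank three. We do not determine which individual exponentials of smaller rank are co-tame.

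\begin{pro}
If a locally nilpotent derivation $D\ne0$ kills a variable, then the normal closure $N'$ of $\exp D$ in $G$ contains an automorphism which is both tame and co-tame.
\end{pro}

\begin{proof}
We may assume that $Dx_1=0$. Put $K=k(x_1)$. Every $K$-derivation of $K[x_2,x_3]$ preserves $B$ after multiplication by a suitable nonzero $q\in k[x_1]$. Call a variable $y$ of $K[x_2,x_3]$ {\it good} if, for one and hence every $z$ with $K[y,z]=K[x_2,x_3]$, the group $N'$ contains a map $(y,z)\mapsto(y,z+c)$ with $c\in K^*$.

By Rentschler's theorem (cf.\ \cite{Fre}), $D=h(y)\partial_z$ for some such pair $(y,z)$. Taking the commutator with $\exp q\partial_y$ lowers $\deg h$ by one, so $y$ is good. For any pair $(y,z)$, the commutator of $\exp c\partial_z$ and $\exp qz\partial_y$ is $\exp(\pm cq\partial_y)$, so $z$ is good whenever $y$ is. By Jung's theorem, all variables are good. Hence $N'$ contains $(x_1,x_2,x_3+c)$ with $0\ne c\in k[x_1]$. Its commutator with $(x_1,x_2+x_3^3,x_3)$ is non-affine, and is triangular after interchanging $x_2$ and $x_3$. It is therefore co-tame.
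\end{proof}

\section{Degree functions}

Put $\omega=dx_1\wedge dx_2\wedge dx_3$. Let $D\neq0$ be an irreducible locally nilpotent derivation, $A:=\ker D$ and $\eta:=\iota_D\omega$. We use the following known facts.
\begin{itemize}
\item $A$ is factorially closed in $B$ and $A=k[f,g]$ for some $f,g$ (Miyanishi). For any such $f,g$ we have $\eta\in k^*df\wedge dg$ (Daigle). See \cite{Fre}.
\item $A\cap D(B)=aA$ for some $a\in A$ (Daigle-Kaliman \cite{DK}). In particular, for $b\in B\setminus A$, the last nonzero term of $Db,D^2b,\ldots$ lies in $aA$.
\item $f\in B$ is a variable if $k(f)\otimes_{k[f]}B$ is a polynomial ring in two variables over $k(f)$ (Kaliman; see \cite{DK}).
\end{itemize}
For a second derivation $D'$ we write $A'$, $a'$, $\eta'$. Criteria similar to the following one appear in \cite{BEE,Kur}.

\begin{lemm}\label{rank}
$D$ has rank three if and only if no nonzero locally nilpotent derivation of $A$ kills $a$. This condition is invariant under field extensions.
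\end{lemm}

\begin{proof}
If such a derivation kills $a$, then $A=k[f,g]$ with $a\in k[f]$ by Rentschler's theorem. Choosing $r\in B$ with $Dr=a$, we get $k(f)\otimes B=k(f)[g,r]$. So $f$ is a variable.

Conversely, suppose that $D$ kills a variable $x$. Over $k(x)$, Rentschler's theorem shows that $D$ is a partial derivative. Hence $a\in k[x]$ and $k(x)\otimes A=k(x)[y]$ for some $y$. A multiple of $\partial_y$ is then a locally nilpotent derivation of $A$ killing $a$.

Finally, the condition says that the derivation $h\mapsto\partial(a,h)/\partial(f,g)$ of $A$ is not locally nilpotent. This does not depend on the field.
\end{proof}

In the rest of the paper, $k$ is algebraically closed and $D\in\cD$. We note that
\begin{equation}\label{stable}
\text{a locally nilpotent derivation $\partial$ of $B$ with $\partial(A)\subset A$ kills $A$.}
\end{equation}
Indeed, $\exp t\partial$ normalizes $k^*D$, so it preserves $aA$. Hence $\partial a=0$, and Lemma \ref{rank} applies.

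A {\it degree function} $\delta$ is the negative of a real quasi-monomial valuation of $k({\bf x})/k$ (cf.\ \cite{JM}). We write $\bar y$ for the leading form of $y$ in the associated graded ring. Choose $y_1,y_2,y_3$ with algebraically independent leading forms. The degree of a differential form, or of a derivation, is the largest degree of its coefficients in the basis given by the $dy_i/y_i$, or by the $y_i\partial/\partial y_i$. It is standard that this does not depend on the $y_i$, and that
\begin{equation}\label{wedge}
\delta(dz_1\wedge\cdots\wedge dz_l)\le\delta(z_1)+\cdots+\delta(z_l),
\end{equation}
with equality exactly when $\bar z_1,\ldots,\bar z_l$ are algebraically independent. For a derivation $\partial$ we have $\delta(\partial)=\max_y\delta(\partial y/y)$. For a form $\alpha$ we have $\delta(\iota_\partial\alpha)\le\delta(\partial)+\delta(\alpha)$, with equality for $3$-forms.

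We call $\delta$ {\it admissible} if $\delta\ge0$ on $B\setminus\{0\}$ and $\delta(\omega)=1$. Then $\delta(\eta)=1+\delta(D)$, and $B^\delta:=\{b\in B\mid\delta(b)\le0\}$ is a factorially closed subalgebra. We call an admissible $\delta$ {\it tight} (for $D$) if $\delta(a)=\delta(\eta)>0$.

\begin{lemm}\label{tight}
If $\delta$ is admissible and $\delta(\eta)>0$, then $\delta(a)\ge\delta(\eta)$. If $\delta$ is tight, then $A=k[f,g]$, where $\bar f,\bar g$ are algebraically independent and one of the following holds:

{\rm (I)} $\delta(f),\delta(g)>0$, and $a=fg+c$ with $c\in k$;

{\rm (II)} $\delta(f)=0$, and $a=Pg+Q$ with $P,Q\in k[f]$ and $\deg P\ge1$.
\end{lemm}

\begin{proof}
Assume that $\delta(a)\le\delta(\eta)$, and write $A=k[f,g]$. By (\ref{wedge}), $\delta(f)+\delta(g)>0$. If $\bar f,\bar g$ are dependent, then both degrees are positive and $\bar g^j=\lambda\bar f^i$ with $i,j$ coprime and $\lambda\in k^*$. If $i$ or $j$ is $1$, we lower one of the degrees by an elementary change of $(f,g)$. This process stops, because the degrees stay in a cyclic group as long as the leading forms are dependent. So we may assume that $\bar f,\bar g$ are independent, or that $i,j\ge2$.

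We claim that $\delta(a)$ is the weighted degree of $a$ as a polynomial in $f,g$. We use the argument of Shestakov-Umirbaev. If the claim fails, the weighted leading part of $a$ is exactly divisible by $(g^j-\lambda f^i)^l$ for some $l\ge1$. Then no cancellation occurs in $\partial_g^la$, so $\delta(\partial_g^la)\ge l(j-1)\delta(g)$. By (\ref{wedge}), $\delta(\partial_gh)+\delta(\eta)\le\delta(h)+\delta(f)$ for $h\in A$. Hence
$$\delta(a)\ge l\bigl((j-1)\delta(g)-\delta(f)+\delta(\eta)\bigr)>\delta(\eta),$$
since $ij-i-j>0$. This contradiction proves the claim.

Say $\delta(f)\le\delta(g)$. If $\delta(a)<\delta(f)+\delta(g)$, then $a\in kg+k[f]$, contrary to Lemma \ref{rank}. Thus $\delta(a)=\delta(\eta)=\delta(f)+\delta(g)$, and $\bar f,\bar g$ are independent. If $\delta(f)=0$, we get (II) by Lemma \ref{rank}. If $\delta(f)>0$, then $g^2$ can occur in $a$ only when $\delta(f)=\delta(g)$, and a linear change removes it. So $a=(\lambda f+\mu)g+Q(f)$, and $\lambda\ne0$ by Lemma \ref{rank}. Replacing $f$ by $\lambda f+\mu$, and then adding a suitable element of $k[f]$ to $g$, we get (I).
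\end{proof}

Let $\delta$ be tight. Put $A_\delta=A$ in type (I), $A_\delta=k(f)[g]$ in type (II), and $B_\delta=A_\delta\otimes_AB$. A {\it slice at $\delta$} is an element $s\in a^{-1}B_\delta$ with $Ds=1$.

Suppose that $a=fg+c$ for some generators $f,g$ of $A$. Then $f,g$ are the factors of the only reducible polynomial in $a+k$, so they are unique up to order and scalars. They can be used in Lemma \ref{tight} for every tight $\delta$, since in type (II) one factor of $a-c$ has degree zero. Let $k(f)_-$ be the space of rational functions of negative degree, including $0$. We set
$$W_\delta:=\begin{cases}k(f)_-+k(g)_-+a^{-1}\bigl(k(f)+k(g)\bigr)&\text{if $a$ has the form $fg+c$,}\\ k(f)_-+a^{-1}k(f)&\text{otherwise.}\end{cases}$$
In the first case $W_\delta$ does not depend on $\delta$. In the second it depends only on $k[f]=A\cap B^\delta$. We have
\begin{equation}\label{W}
W_\delta\cap A=0 .
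\end{equation}
In the first case this holds because the expansion of an element of $aW_\delta$ in descending powers of $f$ and $g$ contains no monomial $f^ig^j$ with $i,j\ge1$. In the second case, compare degrees in $g$.

\begin{lemm}\label{quad}
Let $\delta$ be admissible with $\delta(D)\le0$, and let $b\in B$ satisfy $\delta(b)\le1$ and $D^2b\ne0$. Then $\delta(D)=0$, $\delta$ is tight of type {\rm (II)}, and $D^2b=ha$ with $h\in k[f]$ and $\deg hP\ge2$. The element $s=Db/(ha)$ is a slice at $\delta$, and $\delta$ is the weighted degree on $k({\bf x})=k(f,g,s)$ with weights $(0,1,0)$. Finally, $b=ha(s^2-e)/2$ with $e\in k(f,g)$ and $\delta(e)\le0$.
\end{lemm}

\begin{proof}
Let $D^lb=ha$ be the last nonzero derivative, so $l\geq2$. We have
$$0\le\delta(h)+\delta(a)\le1+2\delta(D)=\delta(\eta)+\delta(D).$$
Hence $\delta(\eta)>0$, and Lemma \ref{tight} shows that $\delta$ is tight and $\delta(D)=\delta(h)=0$. Thus $h$ is a unit of $A_\delta$.

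Let $A_1=A$ if $h\in k$ and $a$ has the form $fg+c$, and let $A_1=A_\delta$ otherwise. Put $B_1=A_1\otimes_AB$, and
$$z=D^{l-2}b/h,\qquad r=Dz,\qquad q=r^2-2az\in A_1.$$
The ring $R=A_1[r,z]$ is spanned over $A_1$ by the $z^i$ and $rz^i$. Their last nonzero derivatives are $D^{2i}z^i\in k^*a^i$ and $D^{2i+1}(rz^i)\in k^*a^{i+1}$. So they form a basis, and $r^2=q+2az$ is the defining relation of $R$.

We show that $R=B_1$. Let $p$ be a prime factor of $a$ in $A_1$. It is prime in $B_1$, and $A_1/p$ is normal. If $q\equiv y^2\pmod p$ with $y\in A_1$, then $p$ divides one of $r\pm y$. This gives $a/p\in A_1\cap D(B_1)=aA_1$, which is absurd. So $r$ has degree two over $A_1/p$ in $B_1/p$. Moreover, $z$ is transcendental over $(A_1/p)[r]$, since $Dr\equiv0$ and $Dz=r\not\equiv0$. Thus $pB_1\cap R=pR$. As $R[1/a]=B_1[1/a]$, we get $R=B_1$. If $l\ge3$, the basis above shows that $a^2$ divides $D^lb=ha$. Hence $l=2$.

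Next we exclude the case $A_1=A$; this gives type (II) and $\deg hP\ge2$. By the Lefschetz principle we may take $k=\mathbb C$. The involution $r\mapsto-r$ of $\operatorname{Spec}R=\mathbb C^3$ has the smooth fixed locus $\Sigma=\{q+2az=0\}$. By Smith theory, $\Sigma$ is acyclic modulo $2$. So it is irreducible, has Euler characteristic $1$, and has only constant units. Let $m$ be the number of zeros of $q$ on the plane curve $\{a=0\}$. Then $\Sigma$ is the disjoint union of $\{a\ne0\}\subset\mathbb C^2$ and $m$ lines. Hence $m=\chi(\{a=0\})$, which is $1$ if $c=0$ and $0$ otherwise. So $a$ has more than $m$ prime factors, and their divisors on $\Sigma$ are supported on the $m$ lines. Some non-constant Laurent monomial in these factors is therefore a unit, a contradiction.

Finally, $\delta(s)\le0$, $\delta(g)=1$ and $\omega\in k^*df\wedge dg\wedge ds$. By (\ref{wedge}), $\delta(s)=0$ and $\bar f,\bar g,\bar s$ are independent. The element $e=s^2-2b/(ha)$ is killed by $D$ and has degree at most $0$.
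\end{proof}

In this situation the residue field of $\delta$ is $k(f,\bar s)$. We write $e_0\in k(f)$ for the residue of $e$.

\begin{lemm}\label{two}
Let $\delta$ be admissible with $\delta(D)\le0$.

{\rm (i)} We have $B^\delta\subset A$.

{\rm (ii)} If all the spaces $\{b\in B\mid\delta(b)\le l\}$ are finite-dimensional, then every locally nilpotent derivation $\partial$ with $\delta(\partial)\le0$ kills $A$.

{\rm (iii)} Suppose that $B^\delta\ne k$ and $\delta(D')\le0$, where $D'\in\cD\setminus\{D\}$. Then $\delta(D)=\delta(D')=0$, and $\delta$ is tight of type {\rm (II)} for both, with $A=k[f,g]$ and $A'=k[f,g']$. There are slices $s,s'$ at $\delta$ for $D,D'$, of degree zero, each generating the residue field over $k(f)$, such that
\begin{equation}\label{ss}
\bar s\bar s'=1/P_1,\qquad\bar g'=P_2\,\bar g\bar s^2,\qquad\bar g=P_3\,\bar g'\bar s'^2\qquad\text{with } P_1,P_2,P_3\in k[f]\setminus k.
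\end{equation}
\end{lemm}

\begin{proof}
(i) An element of $B^\delta\setminus A$ would give $\delta(D)=0$ and $\delta(a)=0$. This contradicts Lemma \ref{tight}.

(ii) The groups $\exp kD$ and $\exp k\partial$ generate a connected linear algebraic group $L$ acting on $\mathbb A^3$. Suppose that its unipotent radical $L_u$ is trivial. Then $L$ is semisimple, so its action is linearizable by Kraft-Popov \cite{KP}. Hence $D$ kills a variable, a contradiction.

So $L_u$ is non-trivial. Take a nonzero central element $\partial_0$ in the Lie algebra of the unipotent group $L_u\cdot\exp kD$. It commutes with $D$, so $\ker\partial_0=A$ by (\ref{stable}). The Lie algebra of $L_u$ commutes with $\partial_0$, so it kills $A$ by (\ref{stable}). Thus $A=B^{L_u}$ is stable under $\partial$, and we apply (\ref{stable}) again.

(iii) By (i), $B^\delta\subset A\cap A'$ has transcendence degree one. Being factorially closed, it is a polynomial ring $k[f]$ (cf.\ \cite{AEH}), and every $f-\lambda$ with $\lambda\in k$ is irreducible in $B$. So $df$ vanishes on no divisor, and $\iota_{D'}\eta=b\,df$ with $0\ne b\in B$. As $\delta(df)=0$, we have $\delta(b)\le\delta(\eta)+\delta(D')$.

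The Lie derivative along $D$ gives $\iota_{[D,D']}\eta=(Db)\,df$. If $Db=0$, then $[D,D']$ kills $A$, so $D'(A)\subset A$, contrary to (\ref{stable}). Hence $b\notin A$, and
$$0\le\delta(a)\le\delta(\eta)+\delta(D)+\delta(D').$$
It follows that $\delta(\eta)>0$. By Lemma \ref{tight}, $\delta(D)=\delta(D')=0$ and $\delta$ is tight of type (II) for $D$. The same holds for $D'$.

Scale $D,D'$ so that $\eta=df\wedge dg$ and $\eta'=df\wedge dg'$. Then $b=Dg'=-D'g$ and $\delta(g)=\delta(g')=1$. Apply Lemma \ref{quad} to $(D,g')$ and to $(D',g)$. We get $s=b/(ha)$, $s'=-b/(h'a')$ and
$$\bar g'=\tfrac12hP\bar g(\bar s^2-e_0),\qquad \bar s'=\frac{-2\bar s}{h'P'(\bar s^2-e_0)}.$$
Since $k(f,\bar s)=k(f,\bar s')$, we must have $e_0=0$. This gives the first two formulas of (\ref{ss}), and the third is symmetric.
\end{proof}

\section{A complex of degree functions}

A {\it model} is a smooth projective variety $Y\supset\mathbb A^3$ with the following properties. The boundary $\Delta=\sum E_j$ has simple normal crossings and is the support of an effective ample divisor $H_0$. Each non-empty $E_J:=\bigcap_{j\in J}E_j$, called a {\it stratum}, is irreducible; here $E_\emptyset=Y$. The models form a directed set on which $G$ acts.

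Put $\deg_j=-\mathrm{ord}_{E_j}$. The $E_j$ form a basis of $N^1(Y)_{\mathbb R}$, and $K_Y+\Delta=-\sum\deg_j(\omega)E_j$ for $K_Y=\operatorname{div}\omega$. For $0\ne b\in B$, let $Z_b$ be the closure of its divisor in $\mathbb A^3$. We identify a real vector $\gamma=(\gamma_j)$ with the linear form $E_j\mapsto\gamma_j$ on $N^1(Y)_{\mathbb R}$.

If $\gamma\ge0$ is supported on a set $J$ with $E_J\ne\emptyset$, let $-\delta_\gamma$ be the monomial valuation at $E_J$ with weights $\gamma_j$. Then $\delta_\gamma(\omega)=-\gamma(K_Y+\Delta)$. For fixed $J$, the functions $\gamma\mapsto\delta_\gamma(b)$ and $\gamma\mapsto\delta_\gamma(D)$ are convex and rational piecewise linear. If $E_J\not\subset Z_b$, then $\delta_\gamma(b)=\gamma(Z_b)$.

Let $C_Y$ be the set of $\gamma$ which are nonnegative on effective divisors and satisfy $\gamma(K_Y+\Delta)=-1$. It is non-empty, because $K_Y+\Delta$ is not pseudo-effective. For an ample $\mathbb R$-divisor $H$, let $\Gamma_H$ be the compact face of $C_Y$ on which $\gamma(H)$ is minimal. We call $\Gamma_H$ a {\it cell}. We say that $H$ is {\it normalized} if this minimum is $1$. Then $K_Y+\Delta+H$ is pseudo-effective, and $\Gamma_H$ is the part of $C_Y$ vanishing on it.

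We use two results from birational geometry.

\smallskip
(A) {\it Let $H$ be nef. Near $K_Y+\Delta+H$, the pseudo-effective cone is rational polyhedral, and each of its rational points is $\mathbb Q$-effective and has a good minimal model.}

Indeed, $\Delta+H=(\Delta-\epsilon H_0)+(H+\epsilon H_0)$ is the sum of a klt boundary and an ample divisor. So this follows from \cite[Theorems C, D and Corollary 1.1.5]{BCHM} and the base point free theorem.

\smallskip
(B) {\it Let $L$ be an integral divisor and $\Theta\ge0$ a $\mathbb Q$-divisor not containing the stratum $E_J$. If $L-K_Y-\sum_{j\in J}E_j-\Theta$ is ample, then every section of $L|_{E_J}$ lying in the multiplier ideal of $\Theta|_{E_J}$ extends to $Y$.}

This is Kawamata-Viehweg vanishing on a log resolution, applied once for each $j\in J$ (cf.\ \cite[Chapter 9]{Laz}).

\smallskip
By (A), each cell is a rational polytope, and is equal to $\Gamma_H$ for some rational $H$. For $H'$ near $H$, the cell $\Gamma_{H'}$ is the face of $\Gamma_H$ on which $H'$ is minimal. In particular, faces of cells are cells. When working with a cell $\Gamma_H$, we take $H$ rational and normalized, and we choose $M\in|m(K_Y+\Delta+H)|$ for some $m\geq1$. The part of $M$ outside $\Delta$ is $Z_q$ for some $q\in B$, and $\gamma(Z_q)=0$ for $\gamma\in\Gamma_H$.

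\begin{lemm}\label{lift}
Let $Z$ be an effective divisor, and $E_J$ a stratum contained in neither $Z$ nor $M$. If $i\notin J$ and $E_J\cap E_i\subset Z$, then the canonical section of $(Z+M-E_i)|_{E_J}$ extends to $Y$.
\end{lemm}

\begin{proof}
Put $\Delta_1=\Delta-E_i-\sum_{j\in J}E_j$, and apply (B) with $\Theta=(1-\epsilon)(Z+\Delta_1)+(1-1/m)M$. The divisor which must be ample is $H+\epsilon(Z+\Delta_1)$. On $E_J$ we have $Z+M-E_i-\Theta\ge-(1-\epsilon)(E_i+\Delta_1)$. So the section lies in the multiplier ideal.
\end{proof}

\begin{lemm}\label{complex}
{\rm (i)} If $J$ is the union of the supports of the elements of a cell, then $E_J$ is a stratum not contained in $M$.

{\rm (ii)} Let $\cS_Y$ be the set of $\delta_\gamma$ with $\gamma$ in a cell of $Y$. If $Y'$ dominates $Y$, then each cell of $\cS_Y$ is a finite union of cells of $\cS_{Y'}$. All elements of $\cS_Y$ are admissible.

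{\rm (iii)} Any finitely many cells of $\cS:=\bigcup_Y\cS_Y$ lie in a contractible finite union of cells of one model.
\end{lemm}

\begin{proof}
(i) Take $I\subset J$ maximal such that $E_I$ is non-empty and not contained in $M$. If $i\in J\setminus I$, then Lemma \ref{lift} with $Z=M$ shows that $|2M-E_i|\neq\emptyset$. But $\gamma(2M-E_i)=-\gamma_i<0$ for some $\gamma$ in the cell. Hence $I=J$.

(ii) Let $\pi:Y'\to Y$ be the morphism, and write $K_{Y'}+\Delta'=\pi^*(K_Y+\Delta)+\sum c_jE'_j$. The $c_j\ge0$ are the log discrepancies. Let $\Gamma'$ be the part of $C_{Y'}$ vanishing on $K_{Y'}+\Delta'+\pi^*H$; it is a polytope by (A). Its elements are supported on $\{j\mid c_j=0\}$. The map $\gamma'\mapsto\gamma'\circ\pi^*$ sends $\Gamma'$ onto $\Gamma_H$, a section being $\gamma\mapsto\gamma\circ\pi_*$.

Given $\gamma\in\Gamma_H$, let $\gamma'$ minimize an ample divisor $H'$ on the fibre over $\gamma$. By linear programming duality, $\gamma'$ minimizes $H'+\pi^*L$ on $\Gamma'$ for some $L\in N^1(Y)_{\mathbb R}$. For small $\epsilon>0$, the divisor $\pi^*(H+\epsilon L)+\epsilon H'$ is ample. By (A), its cell is a face of $\Gamma'$ containing $\gamma'$. For any point $\gamma''$ of this cell, $-\delta_{\gamma''}$ has log discrepancy zero with respect to $(Y,\Delta)$. So it is monomial on $Y$ (cf.\ \cite{JM}), with weights $\gamma''\circ\pi^*$. This proves the first assertion.

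Given $0\ne b\in B$, we can blow up strata until $Z_b$ contains none of them. Then $\delta_\gamma(b)=\gamma'(Z_b)\ge0$.

(iii) By (ii), we may assume that the cells are $\Gamma_{H_1},\ldots,\Gamma_{H_l}$ on one model. As $H$ runs through the convex hull of the $H_i$, only finitely many cells $\Gamma_H$ occur, by (A). Let $\Pi$ be their union. The compact polyhedron $\{(H,\gamma)\mid\gamma\in\Gamma_H\}$ projects onto the convex hull and onto $\Pi$. Both projections have convex fibres, so both are homotopy equivalences.
\end{proof}

Thus $G$ acts on $\cS$, and the cells have dimension at most two. Paths in $\cS$ are always made of finitely many segments with rational end points. After blowing up strata, such a segment is a union of {\it edges}. By an edge we mean the segment $(\delta_t)_{0\le t\le1}$ between the admissible multiples of $\deg_0$ and $\deg_1$, for two components $E_0,E_1$ which meet. An edge in $\cS$ lies in one cell, because cells are faces of $C_Y$.

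A {\it germ} at a rational point $\delta$ is the germ $(\delta_t)$ of a path with $\delta_0=\delta$. Statements about a germ are meant for small $t>0$. If the germ runs along an edge, then $E_0\cap E_1$ defines a place of the residue field $k(E_0)$ of $\delta$. If $\delta(y)=0$, then $\delta_t(y)/t$ is a fixed negative multiple of the order of $\bar y$ at this {\it place of the germ}.

\begin{lemm}\label{prop}
{\rm (i)} For each two-dimensional cell $\Gamma$, there is $b\in B\setminus A$ with $\delta(b)=1$ for all $\delta\in\Gamma$.

{\rm (ii)} Let $(\delta_t)$ be an edge and $0\neq b\in B$. Then $t\mapsto\delta_t(b)$ is a maximum of finitely many functions $(1-t)\delta_0(b_i)+t\delta_1(b_i)$ with $0\ne b_i\in B$.

{\rm (iii)} If $\delta\in\cS$ is rational and $B^\delta=k$, then each $\{b\in B\mid\delta(b)\le l\}$ is finite-dimensional.

{\rm (iv)} If a germ at $\delta$ satisfies $B^\delta=k[f]\neq k$ and $\delta_t(f)=0$, then its place has residue field $k(f)$.

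{\rm (v)} $\cS$ contains the triangle of weighted degrees in $x_1,x_2,x_3$ with nonnegative weights of sum $1$. It also contains the degree function $v_D(b):=\max\{l\mid D^lb\neq0\}$.
\end{lemm}

\begin{proof}
(i) Here $|J|=3$ and $\Gamma$ spans $\mathbb R^J$. So, if $H$ is written as a combination of the $E_j$, its coefficient is $\deg_j(\omega)$ for each $j\in J$. Apply (B) to the point $E_J$, with
$$L=K_Y+\sum_{j\in J}E_j+\lceil2H\rceil,\qquad\Theta=\lceil2H\rceil-2H.$$
We obtain $b\in B$ with $\deg_j(b)=\deg_j(\omega)$ for $j\in J$ and $E_J\not\subset Z_b$. Hence $\delta(b)=1$ on $\Gamma$. The form $\omega/b$ has a nonzero iterated residue at $E_J$, so it is not exact. If $b\in A$, however, then $\omega/b=d(s\eta/b)$ for any $s\in k({\bf x})$ with $Ds=1$.

(ii) Put $C=E_0\cap E_1$. We have $C\not\subset Z_q$ and $\delta_t(q)=0$. If $C\not\subset Z_b$, then $\delta_t(b)$ is affine in $t$. Otherwise, Lemma \ref{lift} with $J=\{0\}$, $i=1$ and $Z=Z_b$ gives $b'\in B$ with
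$$\delta_0(b'-bq)<\delta_0(b),\qquad\delta_1(b')<\delta_1(b).$$
The values of $\delta_0$ and $\delta_1$ on $B\setminus\{0\}$ are discrete and nonnegative. So, by repetition, we reach $b_1$ with $C\not\subset Z_{b_1}$ and $\delta_0(bq^l-b_1)<\delta_0(b)$ for some $l$. By induction on $\delta_0(b)$, some $bq^l$ is a sum $\sum b_i$, where $C\not\subset Z_{b_i}$ and the $\delta_0(b_i)$ are distinct. Then $\delta_t(b)=\max_i\delta_t(b_i)$ for all but finitely many $t$, and hence for all $t$.

(iii) Choose $Y$ so that $\delta$ is a multiple of $\deg_0$. Then $\{\delta\}$ is a cell $\Gamma_H$. The divisor $H-\epsilon\sum_{j\ne0}E_j$ has the same cell and is normalized. So we can choose $M$ containing all the $E_j$ with $j\neq0$. Since $B^\delta=k$, the divisor $M$ has no other component and has Iitaka dimension zero. A good minimal model therefore contracts all these $E_j$. On that model, polynomials of bounded degree $\delta$ are sections of a fixed multiple of $E_0$.

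(iv) Choose $Y$ so that the germ runs along an edge and $f:Y\to\mathbb P^1$ is a morphism. Let $F$ be the fibre over $\infty$. Since $\delta_t(f-\lambda)=0$ for all $\lambda\in k$, the function $f$ is non-constant on $C=E_0\cap E_1$. Apply (B) with
$$L=M+lF,\qquad\Theta=(1-1/m)M+(1-\epsilon)(\Delta-E_0-E_1).$$
Each section of $lF|_C$ is then the restriction of a rational function $y$ with $\operatorname{div}y+L\ge0$. Both $q$ and $qy$ lie in $B^\delta$, so $y\in k(f)$. For large $l$, these sections generate $k(C)$.

(v) The triangle is the cell of $H=-(K_Y+\Delta)$ on $Y=(\mathbb P^1)^3$. For $v_D$, choose $Y$ so that generators of $A$ define a morphism $\pi:Y\to\mathbb P^2$. A general fibre is a smooth rational curve meeting $\Delta$ once, transversally, in the divisor of $v_D$. So its class $\gamma$ lies in $C_Y$, and $\delta_\gamma=v_D$. Take an ample $\mathbb Q$-divisor $H$ with $\gamma(H)=1$. Then $K_Y+\Delta+H$ is trivial on the generic fibre. Hence $K_Y+\Delta+H'$ is $\mathbb Q$-effective for $H'=H+\pi^*\mathcal O(l)$ with $l$ large. It vanishes on $\gamma$, so $\gamma\in\Gamma_{H'}$.
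\end{proof}

\section{Sheets}

Put $F_D:=\{\delta\in\cS\mid\delta(D)\le0\}$. It meets each cell in a rational polytope. An element $\exp hD$ of $U_D$ fixes $\delta$ exactly when $\delta(hD)\le0$, as one sees from the series for $\exp$ and $\log$. Hence $U_D$ preserves $F_D$ and acts freely on its complement. Let $\Phi_D$ be the path component of $F_D$ containing $v_D$.

By Lemma \ref{two} (i), $v_{D'}\notin F_D$ for $D'\ne D$. The triangle of Lemma \ref{prop} (v) also misses $F_D$. Indeed, at a common point all weights would be positive by Lemma \ref{two} (i), and then all $\partial/\partial x_i$ would kill $A$ by Lemma \ref{two} (ii).

An {\it exit} of $F_D$ is a germ $(\delta_t)$ with $\delta=\delta_0\in F_D$ and $\delta_t\notin F_D$. We attach a {\it label} to each exit. Suppose that $\delta$ is tight, that $\delta$ is of type (II) or $\delta_t$ is tight, and that $\delta_t(s)<0$ for some slice $s$ at $\delta$. Then the label is the coset $s+W_\delta$. In all other cases, the label is the exit itself.

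The coset does not depend on $s$. For another such slice $s_1$, the element $y=a(s-s_1)\in A_\delta$ satisfies $\delta_t(y)<\delta_t(a)$. In type (I) this gives $y\in k[f]+k[g]$. In type (II) we have $\delta(y)\le\delta(a)$, so $y=c_1a+c_0$ with $c_i\in k(f)$. Then $\delta_t(c_1)<0$, so $c_1\in k(f)_-$.

A {\it sheet} of $D$ is a class of exits with the same label. Let $\Sigma_D$ be the set of sheets. This construction is compatible with the action of $G$. Moreover,
\begin{equation}\label{free}
\text{$U_D$ acts freely on $\Sigma_D$.}
\end{equation}
Indeed, $\exp hD$ changes $s+W_\delta$ into $s+h+W_\delta$, and (\ref{W}) applies. If $\exp hD$ fixes an exit, then it fixes it pointwise, because it preserves the function $\delta\mapsto\delta(D)$. So again $h=0$.

We record the following consequence of Lemma \ref{prop} (iv). Let $\delta\in\cS$ and $s$ be as in Lemma \ref{quad}, and consider a germ at $\delta$ with $\delta_t(f)=0$. Its place is $\bar s=c$ for some $c\in k(f)\cup\{\infty\}$.
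\begin{itemize}
\item If $c\ne\infty$, then $\delta_t(D)\ge-\delta_t(s-c)>0$. So the germ is an exit with label $s-c+W_\delta$.
\item If $c=\infty$, then (\ref{wedge}) gives $\delta_t(D)=-\delta_t(s)<0$. So the germ is not an exit.
\end{itemize}

\begin{lemm}\label{local}
All exits of $F_D$ lying in one two-dimensional cell $\Gamma$ have the same label.
\end{lemm}

\begin{proof}
Assume that $\Gamma$ contains an exit, and take $b$ as in Lemma \ref{prop} (i). Call $\delta_\gamma\in\Gamma$ {\it generic} if its three weights are linearly independent over $\mathbb Q$. Such points are dense. They have residue field $k$, so they satisfy $B^\delta=k$.

Suppose that $D^2b=0$, and write $Db=ha$. On $\Gamma$ we have $\delta(h)+\delta(a)\le1+\delta(D)=\delta(\eta)$. So each $\delta\in\Gamma$ with $\delta(\eta)>0$ is tight and has $\delta(h)=0$. Taking $\delta$ generic, we see that $h\in k^*$ and that $a$ has the form $fg+c$. Hence $W_\delta$ does not depend on $\delta$. At all these points, $s=b/(ha)$ satisfies $\delta(s)=-\delta(D)$. So every exit in $\Gamma$ has label $s+W_\delta$.

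Suppose that $D^2b\ne0$. By Lemma \ref{quad}, all points of the convex set $\Gamma\cap F_D$ are rational. So it is a single point $\delta$. Use the notation of that lemma. Along any exit in $\Gamma$,
$$\delta_t(\eta)-\delta_t(ha)\le\delta_t(f)-\delta_t(hP)\le-\delta_t(f),$$
because $\deg hP\ge2$. Since $\delta_t(Db)\le\delta_t(\eta)$ and $\delta_t(b)=1<\delta_t(\eta)$, we obtain
$$\delta_t(s)\le-\delta_t(f),\qquad\delta_t(s^2-e)<0.$$
If $\delta_t(f)>0$, the label is therefore $s+W_\delta$. In this case we also have $\delta_t(e)<0$, so $e_0\in k(f)_-$. Such an exit exists, because generic points are dense. If $\delta_t(f)=0$, then the place $\bar s=c$ satisfies $c^2=e_0$. Hence $c\in k(f)_-$, and the label is again $s+W_\delta$.
\end{proof}

Let $x\in\cS\setminus\Phi_D$ be rational. Take a path from $\Phi_D$ to $x$ which meets $\Phi_D$ only at its initial point. Its initial germ is an exit, whose sheet we denote by $\sigma_D(x)$.

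\begin{lemm}
The sheet $\sigma_D(x)$ does not depend on the path.
\end{lemm}

\begin{proof}
Take two such paths, and a path in $\Phi_D$ joining their initial points. All three lie in a contractible finite union $\Pi$ of cells. Triangulate $\Pi$ rationally, so that the cells and paths are subcomplexes and $\Pi\cap F_D$ is a full subcomplex. Let $\Phi$ be the component of $\Pi\cap F_D$ containing the initial points, and let $O$ be its open star.

The two exits lie in one component of $\Pi\setminus\Phi$. Since $O$ is connected and $H_1(\Pi)=0$, the Mayer-Vietoris sequence shows that they lie in one component of $O\setminus\Phi$. So they are joined by a chain of exits in which consecutive terms are sides of a common triangle. Now apply Lemma \ref{local}.
\end{proof}

Thus $\sigma_D$ is constant along paths avoiding $\Phi_D$, and the family $(\sigma_D)$ is $G$-equivariant. Write $\sigma_D(D'):=\sigma_D(v_{D'})$ for $D'\neq D$. The following proposition is proved in the next section.

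\begin{pro}\label{key}
Let $x,y\in\cS$ be rational.

{\rm (i)} If $D\ne D'$ and $x\notin\Phi_D\cup\Phi_{D'}$, then $\sigma_D(x)=\sigma_D(D')$ or $\sigma_{D'}(x)=\sigma_{D'}(D)$.

{\rm (ii)} Only finitely many $D\in\cD$ satisfy $x,y\notin\Phi_D$ and $\sigma_D(x)\ne\sigma_D(y)$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{tree}]
The family $\tau_0=(\sigma_D(x))_{D\in\cD}$ is the same for all rational points $x$ of the triangle of weighted degrees. Let $\cR$ be the set of $\tau\in\prod_D\Sigma_D$ which differ from $\tau_0$ in finitely many entries and satisfy
\begin{equation}\label{cons}
\tau_D=\sigma_D(D')\quad\text{or}\quad\tau_{D'}=\sigma_{D'}(D)\qquad\text{whenever }D\ne D'.
\end{equation}
By Proposition \ref{key}, $\cR$ is a $G$-set containing $\tau_0$. Affine automorphisms fix the barycentre of the triangle, and each $(x_1,x_2,x_3+h(x_1,x_2))$ fixes the vertex $\deg_{x_3}$. These automorphisms generate $\TA_3(k)$, which proves (ii).

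Join $\tau$ to $D$ if $\tau_{D'}=\sigma_{D'}(D)$ for all $D'\ne D$. By Proposition \ref{key}, every family of this form lies in $\cR$, whatever its entry $\tau_D$ is. So the edges at $D$ correspond to the elements of $\Sigma_D$, and (i) follows from (\ref{free}). The graph has no cycle: distinct neighbours of $D$ have distinct $D$-entries, while passing through a vertex $D'\ne D$ does not change the $D$-entry.

It remains to join any $\tau\ne\tau'$ in $\cR$. Write $D'<D$ if $D'\ne D$ and $\tau_{D'}\ne\sigma_{D'}(D)$. By (\ref{cons}), this relation is asymmetric. Applying (\ref{cons}) first to $\tau$ and then to any $\rho\in\cR$, we see that
$$\rho_D\ne\tau_D\ \text{ and }\ D'<D\quad\text{imply}\quad\rho_{D'}\ne\tau_{D'}.$$
Taking for $\rho$ a neighbour of $D''$, we see that $D'<D<D''$ implies $D'<D''$. Taking $\rho=\tau'$, we see that the finite set $I=\{D\mid\tau_D\ne\tau'_D\}$ is closed under passing to smaller elements. A minimal $D\in I$ is therefore adjacent to $\tau$. Replacing $\tau_D$ by $\tau'_D$ gives another neighbour of $D$, for which $I$ is smaller. Induction on $|I|$ completes the proof.
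\end{proof}

\section{Proof of Proposition \ref{key}}

The sets $F_D$ need not be disjoint, so we first describe how two of them meet. Let $\delta\in F_D\cap F_{D'}$ be rational, where $D\ne D'$. By Lemmas \ref{two} (ii) and \ref{prop} (iii), we have $B^\delta\ne k$. So Lemma \ref{two} (iii) applies, and we use its notation.

\begin{lemm}\label{meet}
Each germ at $\delta$ is an exit of $F_D$ with label $s+W_\delta$, or an exit of $F_{D'}$ with label $s'+W'_\delta$. In particular, no germ lies in both $F_D$ and $F_{D'}$.
\end{lemm}

\begin{proof}
We use $\bar s\bar s'=1/P_1$. If $\delta_t(f)>0$, then $\delta_t(s)+\delta_t(s')<0$, so one of the two terms is negative. If $\delta_t(f)=0$, then the value of $\bar s$ or of $\bar s'$ at the place of the germ lies in $k(f)_-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} (i)]
By Lemma \ref{meet}, a path in $\Phi_{D'}$ meets $\Phi_D$ in finitely many points, and at each of them its germs have the label $s+W_\delta$. Hence $\sigma_D$ is equal to $\sigma_D(D')$ at all rational points of $\Phi_{D'}\setminus\Phi_D$. Moreover, this sheet has the label $s+W_\delta$ for each rational $\delta\in\Phi_D\cap\Phi_{D'}$. The same holds with $D$ and $D'$ interchanged.

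Follow a path from $x$ until it first meets $\Phi_D\cup\Phi_{D'}$, say at $\delta$. If $\delta\notin\Phi_D$, then $\sigma_D(x)=\sigma_D(\delta)=\sigma_D(D')$. The case $\delta\notin\Phi_{D'}$ is symmetric. If $\delta$ lies in both sets, apply Lemma \ref{meet} to the germ of the path at $\delta$.
\end{proof}

Part (ii) needs two more lemmas.

\begin{lemm}\label{fin1}
Each edge has a finite set $\Lambda$ of rational points such that, for all but finitely many $D\in\cD$, the set $F_D$ meets the edge only in $\Lambda$.
\end{lemm}

\begin{proof}
Choose rational functions $y_1,y_2,y_3$ whose leading forms are independent for every $\delta_t$. For example, take local equations of $E_0,E_1$ and a function which is non-constant on $E_0\cap E_1$. Then $\delta_t(D)\le0$ if and only if $\delta_t(Dy)\le\delta_t(y)$ for each of their numerators and denominators $y\in B$. The functions $\delta_t(y)$ have finitely many affine pieces $\ell(t)$, which do not depend on $D$.

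Let $F_D$ meet the edge in $[t_0,t_1]$, and suppose that $0<t_0\le1/2$. Just to the left of $t_0$, an affine piece $\mu$ of some $\delta_t(Dy)$ exceeds a piece $\ell$, and $\mu(t_0)=\ell(t_0)$. By Lemma \ref{prop} (ii), $\mu(0)$ and $\mu(1)$ are nonnegative elements of fixed cyclic groups. We have $\mu(1)<\ell(1)$ and $\mu(0)\le2\ell(t_0)$. So there are finitely many possibilities for $\mu$, and hence for $t_0$. By symmetry, there are finitely many possibilities for $t_1$ when $t_1\ge1/2$.

Thus a finite set $\Lambda$ contains an end point of every such interval. By Lemma \ref{meet}, each germ of the edge at a point of $\Lambda$ lies in at most one $F_D$. So only finitely many $D$ give an interval of positive length.
\end{proof}

\begin{lemm}\label{fin2}
Let $\xi,\zeta$ be germs at a rational point $\delta$. Then the set $I$ of $D\in\cD$ for which $\xi$ and $\zeta$ are exits of $F_D$ with different labels is finite.
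\end{lemm}

\begin{proof}
We may assume that $|I|\ge2$. Then Lemma \ref{two} (iii) applies to each pair in $I$, with $B^\delta=k[f]$. Write $\ker D=k[f,g_D]$ for $D\in I$, and fix $D_1\in I$. We define a function $p_\xi:I\to\mathbb R$ which is bounded below. Write $\xi=(\delta_t)$.

If $\delta_t(f)>0$, put $p_\xi(D)=\delta_t(g_D/g_{D_1})/\delta_t(f)$, which is constant for small $t$. It is bounded below, because $\delta_t(f)+\delta_t(g_D)\ge1+\delta_t(D)>1$.

If $\delta_t(f)=0$, then $\bar s$ and $\bar s'$ are finite at the place of $\xi$ for each pair in $I$, because $\xi$ is an exit for both derivations. By (\ref{ss}), $g_D/g_{D_1}$ has a value in $k(f)^*$ at this place. Let $p_\xi(D)$ be the degree of this value. The $k[f]$-module $\{b\in B\mid\delta(b)\le1\}$ is finitely generated. Indeed, $D_1$ acts on it with kernel $k[f]+k[f]g_{D_1}$, and $D_1^3$ kills it by Lemma \ref{quad}. This module contains every $g_D$. So the values above lie in a finitely generated $k[f]$-submodule of $k(f)$, and $p_\xi$ is bounded below.

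Define $p_\zeta$ in the same way, and let $D\ne D'$ be in $I$. One of the two germs, say $\xi$, does not have the label $s+W_\delta$ for $D$. This means that $\delta_t(s)\ge0$ in the first case above, and that the value of $\bar s$ has nonnegative degree in the second. So (\ref{ss}) gives $p_\xi(D')\ge p_\xi(D)+1$. By Lemma \ref{meet}, $\xi$ has the label $s'+W'_\delta$ for $D'$. Hence $\zeta$ does not, and $p_\zeta(D)\ge p_\zeta(D')+1$.

Thus $p_\xi$ and $p_\zeta$ order $I$ in opposite ways, with gaps of at least $1$. Since both are bounded below, $I$ is finite.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} (ii)]
Join $x$ to $y$ by a path made of edges. By Lemma \ref{fin1}, for all but finitely many $D$, the path meets $F_D$ only inside one fixed finite set. If such a $D$ satisfies $\sigma_D(x)\ne\sigma_D(y)$, then at some point of this set the two germs of the path are exits with different labels. By Lemma \ref{fin2}, this happens for only finitely many $D$.
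\end{proof}

\begin{thebibliography}{99}
\bibitem{AEH} S. Abhyankar, P. Eakin and W. Heinzer, On the uniqueness of the coefficient ring in a polynomial ring, J. Algebra 23 (1972).
\bibitem{BEE} M. A. Barkatou, H. El Houari and M. El Kahoui, Characterization of rank two locally nilpotent derivations in dimension three, arXiv:0705.2489.
\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, Publ. Math. IH\'ES 122 (2015).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{BLZ} J. Blanc, S. Lamy and S. Zimmermann, Quotients of higher-dimensional Cremona groups, Acta Math. 226 (2021).
\bibitem{DK} D. Daigle and S. Kaliman, A note on locally nilpotent derivations and variables of $k[X,Y,Z]$, Canad. Math. Bull. 52 (2009).
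\bibitem{Edo} E. Edo, Coordinates of $R[x,y]$: constructions and classifications, Comm. Algebra 41 (2013).
\bibitem{EL} E. Edo and D. Lewis, The affine automorphism group of $\mathbb A^3$ is not a maximal subgroup of the tame automorphism group, Michigan Math. J. 64 (2015).
\bibitem{EL2} E. Edo and D. Lewis, Co-tame polynomial automorphisms, Internat. J. Algebra Comput. 29 (2019).
\bibitem{Fre} G. Freudenburg, {\it Algebraic Theory of Locally Nilpotent Derivations}, 2nd ed., Springer, 2017.
\bibitem{HM} C. Hacon and J. McKernan, The Sarkisov program, J. Algebraic Geom. 22 (2013).
\bibitem{JM} M. Jonsson and M. Musta\c t\u a, Valuations and asymptotic invariants for sequences of ideals, Ann. Inst. Fourier 62 (2012).
\bibitem{KP} H. Kraft and V. L. Popov, Semisimple group actions on the three dimensional affine space are linear, Comment. Math. Helv. 60 (1985).
\bibitem{Kur} S. Kuroda, Wildness of polynomial automorphisms in three variables, arXiv:1110.1466.
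\bibitem{LP} S. Lamy and P. Przytycki, Presqu'un immeuble pour le groupe des automorphismes mod\'er\'es, Ann. H. Lebesgue 4 (2021).
\bibitem{Laz} R. Lazarsfeld, {\it Positivity in Algebraic Geometry II}, Springer, 2004.
\bibitem{Liu} Y. Liu, Special valuations and automorphisms of affine log Calabi-Yau varieties, arXiv:2609.22737.
\bibitem{SU} I. Shestakov and U. Umirbaev, The tame and the wild automorphisms of polynomial rings in three variables, J. Amer. Math. Soc. 17 (2004).
\bibitem{Yas} S. Yasuda, A non-tame and non-co-tame automorphism of the polynomial ring in three variables, arXiv:2011.06311.
\end{thebibliography}

\end{document}
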